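\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{The Miura Map and White Noise for the KP-II Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a global flow for the Kadomtsev--Petviashvili II equation on the cylinder $\T_x\times\R_y$ with two-dimensional white noise as initial datum, and we prove that it preserves white noise. Positive solutions of the stochastic heat equation provide preimages of white noise under the Miura map. We show that they define commuting, measure-preserving B\"acklund transformations, and that suitable iterates of these converge in probability. The limit solves KP-II in its squared eigenfunction form, and also in its usual form with a renormalized nonlinearity.
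\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and Main Results}

The Kadomtsev--Petviashvili II (KP-II) equation
\begin{equation}\label{KP}
u_t+u_{xxx}-6uu_x+3\partial_x^{-1}u_{yy}=0
\end{equation}
has the Miura map $v\mapsto u=v_x+v^2-\partial_x^{-1}v_y$. For functions of $x$ alone, Kappeler, Perry, Shubin and Topalov \cite{KPST} described the preimages of a distribution $u$. They are the logarithmic derivatives of the positive solutions of $\psi''=u\psi$, and each of them factors the Schr\"odinger operator. In two variables, the substitution $v=\psi_x/\psi$ leads to the heat equation
\begin{equation}\label{heat}
\psi_y=\psi_{xx}-u\psi .
\end{equation}

We use this correspondence to solve \eqref{KP} with white noise data. Since KP-II is Hamiltonian and conserves the $L^2$ norm, it formally preserves white noise. For the Korteweg--de Vries (KdV) equation this is a theorem, both on the circle \cite{QV} and on the line \cite{KMV}. For KP-II, to our knowledge, no dynamics has been constructed for such data. The deterministic theory needs square integrability in $y$, whereas white noise is not locally in $L^2_yH^s_x$ for any $s$.

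We take $x\in\T=\R/\Z$ and $y\in\R$, and impose mean zero in $x$, so that $\partial_x^{-1}$ is defined. Fix any $\sigma>0$. White noise is the centered Gaussian measure $\mu$ on $H^{-2}_{\rm loc}(\T\times\R)$ with
\[
\E|\la u,\varphi\ra|^2=2\sigma^2\Big\|\varphi-\int_\T\varphi\,dx\Big\|^2_{L^2(\T\times\R)} .
\]
We read \eqref{heat} in It\^o's sense. For each $\kappa\in\R$ it almost surely has a positive solution $\psi_\kappa$ on $\R^2$ with $\psi_\kappa(x+1,y)=e^\kappa\psi_\kappa(x,y)$, unique up to a constant factor. Define the Miura preimage and the B\"acklund transformation
\[
v_\kappa=\partial_x\log\psi_\kappa,\qquad D_\kappa u=u-2\partial_xv_\kappa .
\]
Maps which agree $\mu$-almost everywhere are identified.

\begin{theorem}\label{thm.B}
The maps $D_\kappa$, $\kappa\in\R$, are invertible and preserve $\mu$. They commute with each other and with translations.
\end{theorem}

For large $\kappa$, the map $D_\kappa$ is close to a translation, which we remove. Let $\nu=\nu_\kappa$ be the probability measure on $(0,\infty)$ with density proportional to
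\[
\exp\big(-\kappa r+\tfrac12\sigma^2\{r\}(1-\{r\})\big),
\]
where $\{r\}$ is the fractional part. Let $a$ be its mean and $2b$ its variance. Then
\begin{equation}\label{ab}
a=\kappa^{-1}+\tfrac12\sigma^2\kappa^{-2}+O(\kappa^{-3}),\qquad b=\tfrac12a^2+O(\kappa^{-4}).
\end{equation}
Put $(E_\kappa u)(x,y)=(D_\kappa u)(x+a,y+b)$.

\begin{theorem}\label{thm.flow}
For each $t\in\R$, the iterates $E_\kappa^{\lfloor12\kappa^3t\rfloor}u$ converge in probability as $\kappa\to+\infty$. The limits $\Phi_tu$ have the following properties.\newline
(i) Each $\Phi_t$ preserves $\mu$.\newline
(ii) $\Phi_0$ is the identity, $\Phi_{t+s}=\Phi_t\Phi_s$, and $t\mapsto\Phi_tu$ is continuous in probability.\newline
(iii) $\Phi_t$ commutes with translations and with every $D_\kappa$.
\end{theorem}

The square of white noise is undefined, so we must say in what sense $\Phi_t$ is the KP-II flow. Let $\psi=\psi_0$, and let $\chi$ be the positive periodic solution of $-\chi_y=\chi_{xx}-u\chi$ for which $\rho=\psi\chi$ has $\int_\T\rho\,dx=1$. The Lax equations of KP-II give
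\begin{equation}\label{Lax}
\rho_t+4\rho_{xxx}=6\,\partial_x(u\rho+2\psi_x\chi_x).
\end{equation}
Conversely, for smooth functions, \eqref{Lax} implies \eqref{KP}; see Appendix \ref{app.smooth}. The advantage of \eqref{Lax} is that It\^o calculus defines both of its products for white noise (Section \ref{sec.prod}).

Write $e_p(x)=e^{ipx}$ for $p\in2\pi\Z$. Let $\mathcal T$ be the span of the functions $\theta(y)e_p(x)$ with $\theta\in C_0^\infty(\R)$. For $\varphi\in\mathcal T$ put
\[
F_\varphi(u)=\la\rho,\varphi\ra,\qquad
\mathcal A_\varphi(u)=4\la\rho,\varphi_{xxx}\ra-6\la u\rho+2\psi_x\chi_x,\varphi_x\ra .
\]

\begin{theorem}\label{thm.eq}
The flow $\Phi_t$ solves \eqref{Lax}. More precisely, for all $\varphi\in\mathcal T$ and $t\in\R$ we have $\mathcal A_\varphi\in L^1(\mu)$ and
\begin{equation}\label{integral}
F_\varphi\circ\Phi_t-F_\varphi=\int_0^t\mathcal A_\varphi\circ\Phi_s\,ds\qquad\text{in }L^1(\mu).
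\end{equation}
It is the only family of maps satisfying \eqref{integral} and (i)--(iii) of Theorem \ref{thm.flow}.
\end{theorem}

Equation \eqref{KP} itself holds once the nonlinearity is renormalized. Let
\[
u^\kappa(t)=E_\kappa^{\lfloor12\kappa^3t\rfloor}u,\quad
q^\kappa(t)=\frac2a\big(v_\kappa[u^\kappa(t)]-\kappa\big),\quad
C_\kappa=\frac{2(\kappa a-1)}{a^2}=\sigma^2\kappa+O(1).
\]
The derivative of the square of $q^\kappa$ is defined by mollification in $x$, as for the stochastic Burgers equation.

\begin{theorem}\label{thm.KP}
Let $u(t)=\Phi_tu$. As $\kappa\to+\infty$,
\[
q^\kappa\to u,\qquad 3\,\partial_x(q^\kappa+C_\kappa)^2\to u_t+u_{xxx}+3\partial_x^{-1}u_{yy}.
\]
Both limits hold in $L^2(\mu)$ after pairing with $e_p(x)\theta(y,t)$, $\theta\in C_0^\infty(\R^2)$.
\end{theorem}

The constant $C_\kappa$ corresponds to a frame moving in the $x$ direction. We do not prove that other regularizations, such as Galerkin truncations, converge to $\Phi_t$, and we do not treat $\T^2$ or $\R^2$.

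The main step is to find $F_\varphi\circ E_\kappa-F_\varphi$, averaged along the orbit, with an error $o(\kappa^{-3})$. We do this one horizontal line at a time. On a fixed line, the Miura preimages of $u,D_\kappa u,D_\kappa^2u,\dots$ are \emph{independent} one-dimensional white noises. The estimate thus reduces to one for products of independent linear operators.

Earlier work, and the sources of the ideas we use, are discussed in Appendix \ref{app.work}.

\section{Preliminaries}

All pairings $\la\cdot,\cdot\ra$ are bilinear, and $A^t$ is the transpose of $A$. The norm $\|\cdot\|$ is that of $L^2(\T)$. Frequencies $k,l,p$ lie in $2\pi\Z$, $\la k\ra=(1+k^2)^{1/2}$, and $\Pi_\Lambda$ projects onto $|k|\le\Lambda$. We put $T_cf(x)=f(x-c)$ and $\mathcal F_\lambda=e^{\lambda x}L^2(\T)$. The notation $f\propto g$ means that $f/g$ is a nonzero constant. Implicit constants do not depend on the large parameter $\kappa$.

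\subsection{Rows and Their Resolvents}

A \emph{bridge} is a stationary centered Gaussian process $\beta$ on $\T$ with covariance
\[
\gamma(x)=\tfrac12\sigma^2(x^2-x+\tfrac16),\qquad 0\le x\le1 .
\]
It is $\sigma$ times a Brownian bridge with its mean subtracted. The periodic function $\gamma$ is Lipschitz, and $\gamma''$ is a finite measure on $\T$. The same holds for $\E e^{\beta(x)+\beta(0)}=e^{\gamma(0)+\gamma(x)}$. Hence the Fourier coefficients of $e^\beta$, which are orthogonal by stationarity, satisfy
\begin{equation}\label{ebeta}
\E|\widehat{e^\beta}(k)|^2\lesssim\la k\ra^{-2}.
\end{equation}

A \emph{row of mean $m$} is a distribution $v=m+\beta'$ with $\beta\in C(\T)$ of mean zero. It is \emph{white} if $\beta$ is a bridge. Put $h_v=e^{mx+\beta}$. For $\lambda\ne m$, the inverse of $v-\partial_x$ on $\mathcal F_\lambda$ is
\[
R_vf(x)=h_v(x)\int_x^\infty\frac f{h_v}\quad(\lambda<m),\qquad
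R_vf(x)=-h_v(x)\int_{-\infty}^x\frac f{h_v}\quad(\lambda>m).
\]
On $\mathcal F_m$ we define $R_vf=h_v\int_\T f/h_v$. If each $\mathcal F_\lambda$ is identified with $L^2(\T)$, this is the limit of $(m-\lambda)R_v$ as $\lambda\to m$. In all cases $R_v$ depends continuously, in operator norm, on $\beta\in C(\T)$.

\subsection{Positive Solutions of the Heat Equation}

We use the following known facts about \eqref{heat} under $\mu$. They are usually stated for $\lambda=0$ and for noise which includes the zero mode in $x$. That mode only multiplies solutions by a function of $y$. General $\lambda$ is obtained from the shear
\begin{equation}\label{shear}
u\mapsto u(x+2\lambda y,y),\qquad \psi\mapsto e^{\lambda x+\lambda^2y}\psi(x+2\lambda y,y),
\end{equation}
which preserves $\mu$.

(H1) The propagator $U(y,s)$, $s<y$, on $\mathcal F_\lambda$ has a jointly continuous, strictly positive kernel which depends only on the noise between $s$ and $y$. It satisfies $U(y,s)U(s,s')=U(y,s')$, and its transpose is the propagator of the backward equation. See \cite{Mu,GK}.

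(H2) There is a positive solution $\psi_\lambda$ in $\mathcal F_\lambda$, defined for all $y$. Up to a factor, $\psi_\lambda(y)$ depends only on the noise below $y$. For fixed $y$, almost surely, any positive continuous $f_n\in\mathcal F_\lambda$ with $U(y+n+1,y+n)f_n\propto f_{n+1}$ for all $n\in\Z$ satisfy $f_0\propto\psi_\lambda(y)$. Indeed, these propagators are independent, identically distributed strict contractions for Hilbert's projective metric. See \cite{Si,Ro}.

(H3) For each $y$, $v_\lambda(y)=\partial_x\log\psi_\lambda(y)$ is a white row of mean $\lambda$. See \cite{BG,FQ}.

(H4) If $j_\varepsilon$ is a mollifier in $x$, then $\partial_x(j_\varepsilon*v_\lambda)^2$ converges, in probability and as a distribution in $(x,y)$, to $(\partial_y-\partial_x^2)v_\lambda+u_x$. See \cite{GJ,GP}. We need this only for Theorem \ref{thm.KP}.

The analogues of (H2) and (H3) hold for the backward solution $\chi_\lambda\in\mathcal F_{-\lambda}$, which depends on the noise above $y$. We write $\psi=\psi_0$ and $\chi=\chi_0$. The pairing $Z=\la\chi(y),\psi(y)\ra$ is independent of $y$, and $\rho=\psi\chi/Z$. At a fixed $y$ we may normalize $\psi=e^\beta$ and $\chi=e^{\beta^*}$ with independent bridges. Then $Z\ge1$ by Jensen's inequality.

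\subsection{The Products $u\rho$ and $\psi_x\chi_x$}\label{sec.prod}

Fix $y_0<y_1$ and normalize $\psi(y_0)=e^\beta$. Then $\psi$ is adapted, and \eqref{ebeta} and It\^o's isometry give $\E|\widehat\psi(k,y)|^2\lesssim\la k\ra^{-2}$ on $[y_0,y_1]$.

Consider sources $S$ which are finite sums of terms $\varphi\,\partial_x^j\psi$, $j\le2$, and $\varphi u\psi$, with $\varphi\in\mathcal T$. Put
\[
Y(y)=\int_{y_0}^ye^{(y-s)\partial_x^2}S(s)\,ds,
\]
where the terms containing $u$ are It\^o integrals. Estimating each Fourier mode gives $\E|\widehat Y(k,y)|^2\lesssim\la k\ra^{-2}$. So $Y$ is adapted and continuous with values in $L^2(\mu\otimes dx)$. Picard iteration gives a unique mild solution of
\begin{equation}\label{forced}
\Xi_y=\Xi_{xx}-u\Xi+S,\qquad \Xi(y_0)=0,
\end{equation}
and $\sup_y\E\|\Xi\|^2\lesssim\sup_y\E\|Y\|^2$. Define
\[
[S]_{y_0}^{y_1}=Z^{-1}\la\chi(y_1),\Xi(y_1)\ra .
\]
This does not depend on the normalizations of $\psi$ and $\chi$. By (H1), it is additive in the interval. We write $[S]$ when the interval contains the support of $S$.

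If $S$ is a square integrable function, Duhamel's formula gives $[S]=Z^{-1}\iint\chi S$. If $S$ has no term containing $u$, the bound on $\widehat Y$ shows that $[S]$ is the limit in probability of $Z^{-1}\int\la\Pi_\Lambda\chi,S\ra\,dy$. Accordingly we set
\[
\la u\rho,\varphi\ra=[\varphi u\psi],\qquad \la\psi_x\chi_x,\varphi\ra=-[(\varphi\psi_x)_x].
\]
With these definitions,
\begin{equation}\label{Sphi}
\mathcal A_\varphi=[S_\varphi],\qquad S_\varphi=4\big((\varphi\psi)_{xxx}-\varphi\psi_{xxx}\big)-6\varphi_xu\psi .
\end{equation}

For fixed $p$, let $Qf=e_pf''-(e_pf)''$, so that $Qe_k=(p^2+2pk)e_{k+p}$.

\begin{lemma}\label{lem.current}
For each $y$, the random variables $Z^{-1}\la\Pi_\Lambda\chi(y),Q\psi(y)\ra$ converge in $L^2(\mu)$ at the rate $O(\Lambda^{-1/2})$. The limit is the distributional derivative of $y\mapsto\la\rho(y),e_p\ra$.
\end{lemma}

\begin{proof}
Normalize at $y$, so that $Z\ge1$. By independence and \eqref{ebeta}, the frequencies above $\Lambda$ contribute at most $C\sum_{|k|>\Lambda}k^2\la k\ra^{-4}$ to the second moment.

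For $\theta\in C_0^\infty(y_0,y_1)$, the function $\theta e_p\psi$ solves \eqref{forced} with $S=\theta'e_p\psi+\theta Q\psi$, and it vanishes at $y_1$. Thus $[S]=0$, which is the second claim.
\end{proof}

\subsection{Convergence in Probability}

\begin{lemma}\label{lem.soft}
(a) Let $\mathfrak F$ be a family of functions generating the Borel $\sigma$-algebra modulo $\mu$-null sets, and let the maps $g_n$ preserve $\mu$. Suppose that $F\circ g_n$ is Cauchy in probability for each $F\in\mathfrak F$. Then $g_n$ converges in probability to a $\mu$-preserving map $g$, and $H\circ g_n\to H\circ g$ in probability for each measurable $H$ with values in a Polish space. If $F\circ g_n\to F$ for each $F\in\mathfrak F$, then $g$ is the identity.

(b) Let $X_n\to X$ in probability in a Polish space. Suppose that $(X_n,Y_n)\to(X,f(X))$ in law, where $f$ is measurable with values in a separable Hilbert space. Then $Y_n\to f(X)$ in probability.
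\end{lemma}

\begin{proof}
(a) Composition with $g_n$ is an isometry of $L^1(\mu)$. It converges on bounded Lipschitz functions of finitely many members of $\mathfrak F$. These are dense, so it converges on all of $L^1(\mu)$. Approximating the identity map by simple functions shows that $g_n$ is Cauchy in probability. The limit preserves $\mu$, and Lusin's theorem gives the claim about $H$. In the last case the limiting isometry is the identity.

(b) Choose a bounded Lipschitz $h$ with $\E\min(1,|f(X)-h(X)|)<\varepsilon$. Then $\E\min(1,|Y_n-h(X_n)|)<\varepsilon$ for large $n$, while $h(X_n)\to h(X)$ in probability.
\end{proof}

\section{Products of Independent Resolvents}\label{sec.rows}

In this section we show that a product of resolvents of independent white rows of large mean approximates the propagator of \eqref{heat}. We also allow a source term.

Let $V=\kappa+\beta'$ be a white row. For a weight $g$ on $(0,\infty)$, put
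\[
A_V[g]f(x)=\int g(r)\,\mathcal E(x,r)f(x+r-a)\,\nu(dr),\qquad
\mathcal E(x,r)=e^{\beta(x)-\beta(x+r)-\gamma(0)+\gamma(r)}.
\]
Note that $\E\,\mathcal E=1$. By the definition of $\nu$,
\begin{equation}\label{AR}
A_V:=A_V[1]=c_\kappa R_VT_a
\end{equation}
with a deterministic $c_\kappa>0$. When $\mathcal F_\lambda$ is identified with $L^2(\T)$, the operator $A_V$ becomes $A_V[g_\lambda]$ with $g_\lambda=e^{\lambda(r-a)}$. Its mean $\bar A$ is the Fourier multiplier
\[
m(k)=\int e^{(\lambda+ik)(r-a)}\nu(dr).
\]

For fixed $\lambda$ and $k$ we have $m(k)=1+b(\lambda+ik)^2+o(b)$. Uniformly in $k$,
\begin{equation}\label{mbound}
|m(k)|^2\le(1+Cb)(1+ck^2/\kappa^2)^{-1}.
\end{equation}
To see this, note that $m(0)=1+O(b)$, and that $m(k)/m(0)$ is the characteristic function of a law which, after scaling by $\kappa$, tends to a centered exponential law. Use Taylor's formula for small $|k|/\kappa$, this convergence for intermediate $|k|/\kappa$, and one integration by parts for large $|k|/\kappa$. It follows that, for $1\le n\lesssim\kappa^2$,
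\begin{equation}\label{msums}
\sum_{i=0}^n\big(|m(k)|^i+|m(k)|^{2i}\big)\lesssim\frac{\kappa^2+k^2}{\la k\ra^2},\qquad
\sum_k|m(k)|^{2n}\lesssim\frac\kappa{\sqrt n}.
\end{equation}

A weight $g$, which may depend on $\kappa$, is \emph{admissible} if $|g|+\kappa^{-1}|g'|\lesssim e^{\kappa r/2}$ and the limit $\alpha=\lim\kappa\int rg\,d\nu$ exists. We need two examples. For $g_\lambda$ we have $\alpha=1$, and for $g=\kappa(1-e^{-ip(r-a)})$ we have $\alpha=ip$. Put $N[g]=A_V[g]-\E A_V[g]$ and $N_{kl}=\la e_{-k},N[g]e_l\ra$.

\begin{lemma}\label{lem.var}
Let $g$ be admissible.\newline
(a) For fixed $k$ the random variables $N_{kl}$ are orthogonal, and
\[
\E|N_{kl}|^2\lesssim(\kappa^2+k^2+l^2)^{-1}.
\]
(b) For fixed $k$ and $l$, $\ \E|\kappa N_{kl}+\alpha\widehat{\beta'}(k-l)|^2\to0$.
\end{lemma}

\begin{proof}
(a) Translating the row by $c$ preserves its law and multiplies $N_{kl}$ by $e^{i(l-k)c}$. This gives orthogonality. Let $n(r)$ be the density of $g\nu$, so that $|n|+\kappa^{-1}|n'|\lesssim\kappa e^{-\kappa r/2}$. Then
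\begin{gather*}
\E|N_{kl}|^2=\iint n(r)\overline{n(s)}\,e^{il(r-s)}H(r,s)\,dr\,ds,\qquad
H=\int_\T e^{i(l-k)z}(e^{\Gamma}-1)\,dz,\\
\Gamma=\gamma(z+r-s)-\gamma(z+r)-\gamma(z-s)+\gamma(z).
\end{gather*}
The function $\Gamma$ is bounded and Lipschitz, and
\[
\partial_r\partial_se^\Gamma=e^\Gamma\big(\Gamma_r\Gamma_s-\gamma''(z+r-s)\big).
\]
Integration in $z$ gives $|H_{rs}|\lesssim1$. Since $H$ vanishes when $r=0$ or $s=0$, also $|H_r|\lesssim s$, $|H_s|\lesssim r$ and $|H|\lesssim rs$.

The last bound gives $\E|N_{kl}|^2\lesssim\kappa^{-2}$. Integrating by parts once in $r$ and once in $s$ gives $\E|N_{kl}|^2\lesssim l^{-2}$. The substitution $z\mapsto z-r+s$ replaces $e^{il(r-s)}$ by $e^{ik(r-s)}$, and the same argument then gives $\E|N_{kl}|^2\lesssim k^{-2}$.

(b) Replace $\mathcal E-1$ by $\beta(x)-\beta(x+r)$. The second moment of the error is given by the formula above, with $e^\Gamma-1-\Gamma$ in place of $e^\Gamma-1$. Since $|\Gamma|\lesssim r$ and $\int_\T|\Gamma|\,dz\lesssim rs$, it is $O(\kappa^{-3})$. What remains of $N_{kl}$ is
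\[
-\widehat{\beta'}(k-l)\int g(r)e^{il(r-a)}\int_0^re^{i(k-l)s}\,ds\,\nu(dr),
\]
and the integral equals $\int rg\,d\nu+O(\kappa^{-2})$.
\end{proof}

Let $V_1,V_2,\dots$ be independent white rows of mean $\kappa$, with operators $A_n$ and $N_n$. Their \emph{noise} is the random functional
\begin{equation}\label{noise}
\varphi\mapsto\sqrt{2b}\,\sum_n\la V_n-\kappa,\varphi(\cdot,nb)\ra .
\end{equation}
In the \emph{standard coupling} the rows are built from a sample $u$ of $\mu$:
\[
V_n=\kappa+(2b)^{-1/2}\int_{(n-1)b}^{nb}u\,dy .
\]
Then \eqref{noise} tends to $\la u,\varphi\ra$ in $L^2$ for test functions supported in $y>0$. We use this coupling for the rest of the section, and keep $nb$ in a fixed bounded interval.

We shall need a norm slightly weaker than that of $L^2$:
\[
\|f\|_\kappa^2=\sum_k(1+|k|/\kappa)^{-1}|\widehat f(k)|^2 .
\]
For an adapted sequence $f_n$, put $I_n^g(f)=\sum_{i=1}^n\bar A^{n-i}N_i[g]f_{i-1}$. The terms of this sum are orthogonal. Lemma \ref{lem.var}(a) and \eqref{msums} give
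\begin{align}
\E\|I_n^g(f)\|^2&\lesssim\kappa^{-1}\sum_{i<n}(n-i)^{-1/2}\,\E\|f_i\|_\kappa^2,\label{I1}\\
\E|\widehat{I_n^g(f)}(k)|^2&\lesssim\la k\ra^{-2}\max_i\E\|f_i\|^2.\label{I2}
\end{align}
For the term $i=n$ of $I_n^g$ in \eqref{I1}, we used $\sum_k(\kappa^2+k^2+l^2)^{-1}\lesssim(\kappa+|l|)^{-1}$.

Write $f_n\Rightarrow f$ if $f(y)$ is adapted and continuous in mean square with values in $L^2(\T)$, and $\max_n\E\|f_n-f(nb)\|_\kappa^2\to0$ as $\kappa\to\infty$. For such $f$ put
\[
I(f)(y)=-\int_0^ye^{(y-s)(\partial_x+\lambda)^2}\big(f(s)u(s)\big)\,ds .
\]

\begin{lemma}\label{lem.conv}
(a) If $f_n\Rightarrow f$ and $g$ is admissible, then $I_n^g(f)\Rightarrow\alpha I(f)$.\newline
(b) Let $f_n=Y_n+I_n^{g_\lambda}(f)$ with $Y_n$ adapted. Then $\max_n\E\|f_n\|_\kappa^2\lesssim\max_n\E\|Y_n\|_\kappa^2$. If $Y_n\Rightarrow Y$, then $f_n\Rightarrow f$, where $f=Y+I(f)$.
\end{lemma}

\begin{proof}
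(a) By \eqref{I1} and the corresponding bound for $I$, we may assume that $f_n=f(nb)$ and that $f$ has finitely many Fourier modes. By \eqref{I2} and its analogue for $I$, it suffices to treat one output frequency $k$ at a time.

By Lemma \ref{lem.var}(b), we may then replace $N_i[g]$ by multiplication by $-\alpha\int_{(i-1)b}^{ib}u\,dy$. The errors are orthogonal, each has second moment $o(\kappa^{-2})$, and there are $O(\kappa^2)$ of them. The result is an It\^o Riemann sum for $\alpha I(f)$.

(b) The bound follows from \eqref{I1} and Gronwall's inequality with the kernel $(y-s)^{-1/2}$, because $\kappa^{-1}\sim\sqrt{2b}$. Apply it to $f_n-f(nb)$, whose forcing term tends to zero by (a).
\end{proof}

\begin{corollary}\label{cor.prod}
Let $f_0\in\mathcal F_\lambda$ have finite second moment and be independent of the noise in $y>0$. Then $f_n=A_n\cdots A_1f_0$ satisfies $\E|\widehat{f_n}(k)|^2\lesssim\E|\widehat{f_0}(k)|^2+\la k\ra^{-2}\E\|f_0\|^2$, and $\max_n\E\|f_n-U(nb,0)f_0\|^2\to0$.
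\end{corollary}

\begin{proof}
Apply Lemma \ref{lem.conv}(b) with $Y_n=\bar A^nf_0$. Then \eqref{I1} bounds $\E\|f_n\|^2$, and \eqref{I2} gives the bound on each mode. That bound controls the high frequencies uniformly.
\end{proof}

Now let $\lambda=0$, $J=\lfloor1/b\rfloor$ and $\Lambda=\kappa^8$. Let $f_0=e^\beta$ and $\chi=e^{\beta^*}$, with bridges independent of each other and of the noise in $0<y<1$. Given numbers $\theta_n$, define
\begin{equation}\label{rec}
\begin{gathered}
f_n=A_nf_{n-1},\qquad \Xi_n=A_n\Xi_{n-1}+S_n,\qquad \Xi_0=0,\\
S_n=\kappa\,\theta_n\Pi_\Lambda\big(A_n(e_pf_{n-1})-e_pf_n+bQf_n\big).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem.neg}
The negative moments of $Z_\kappa=\la\chi,f_J\ra$ are bounded uniformly in $\kappa$.
\end{lemma}

\begin{proof}
We have $\E Z_\kappa=e^{\gamma(0)}$ and $\E Z_\kappa^2\lesssim1$. By the Paley--Zygmund and Markov inequalities, there are $t_1<t_2$ and $c\in(0,1)$, independent of $\kappa$, with
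\[
\mathbb P(\log Z_\kappa\le t_1)\le1-c,\qquad \mathbb P(\log Z_\kappa\le t_2)\ge1-c/2 .
\]
Now $Z_\kappa$ is an integral, against a positive measure, of exponentials of linear functionals of the bridges. So $\log Z_\kappa$ is a convex function of a Gaussian vector. Ehrhard's inequality \cite{Eh} implies that $t\mapsto\mathcal N^{-1}(\mathbb P(\log Z_\kappa\le t))$ is concave, where $\mathcal N$ is the normal distribution function. The two bounds above therefore give a uniform Gaussian bound for the lower tail of $\log Z_\kappa$.
\end{proof}

\begin{proposition}\label{prop.source}
The random variable $X_\kappa=Z_\kappa^{-1}\la\chi,\Xi_J\ra$ satisfies
\[
\|X_\kappa\|_{L^{3/2}}\lesssim\max|\theta_n| .
\]
Suppose that $\max|\theta_n-\theta(nb)|\to0$ with $\theta$ smooth. Put $f(y)=U(y,0)f_0$, and let $\Xi$ solve \eqref{forced} on $[0,1]$ with the source $S_{\theta e_p}$ of \eqref{Sphi}, built from $f$ in place of $\psi$. Then, in probability,
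\[
X_\kappa\to\frac16\,\frac{\la\chi,\Xi(1)\ra}{\la\chi,f(1)\ra}.
\]
\end{proposition}

\begin{proof}
Assume $|\theta_n|\le1$. We have $\Xi_n=Y_n+I_n^1(\Xi)$ with $Y_n=\sum_{i\le n}\bar A^{n-i}S_i$. Put $g=\kappa(1-e^{-ip(r-a)})$, so that $\kappa(A_ne_p-e_pA_n)=A_n[g]e_p$. Then
\[
S_n=\theta_n\Pi_\Lambda\big(Mf_{n-1}+N_n[g](e_pf_{n-1})+\kappa bQN_n[1]f_{n-1}\big),
\]
where $Me_k=M(k)e_{k+p}$ and
\[
M(k)=\kappa\big(m(k+p)-m(k)+b(p^2+2pk)m(k)\big).
\]
We estimate the three contributions to $Y_n$ in turn. By Corollary \ref{cor.prod} and \eqref{ebeta}, $\E|\widehat{f_n}(k)|^2\lesssim\la k\ra^{-2}$.

\emph{First term.} We claim that $|M(k)|\lesssim\la k\ra^2/(\kappa^2+k^2)$. For $|k|\le\kappa$, this follows from $m'(k)=-2bk+O(k^2\kappa^{-3})$ and $m(k)=1+O(k^2\kappa^{-2})$. For $|k|>\kappa$, it follows from $|m'|\lesssim\kappa^{-1}$ and \eqref{mbound}. By \eqref{msums} and Minkowski's inequality, the contribution to $\widehat{Y_n}(k+p)$ has second moment $O(\la k\ra^{-2})$.

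The third central moment of $\nu$ is $(2+o(1))\kappa^{-3}$. For fixed $k$, this gives
\[
M(k)/b\to-\tfrac{2i}3\big((k+p)^3-k^3\big).
\]
By dominated convergence in $k$, the contribution converges to the Duhamel integral of $\frac23\theta\big((e_pf)'''-e_pf'''\big)$.

\emph{Second term.} This is bounded by \eqref{I1}. By Lemma \ref{lem.conv}(a) and \eqref{I2}, it converges to the Duhamel integral of $-ip\,\theta e_puf$.

\emph{Third term.} By orthogonality, Lemma \ref{lem.var}(a) and \eqref{msums}, its contribution to $\widehat{Y_n}(k+p)$ has second moment at most a constant times
\[
\frac{\la k\ra^2}{\kappa^2}\cdot\frac1{\kappa^2+k^2}\cdot\frac{\kappa^2+k^2}{\la k\ra^2}=\kappa^{-2}.
\]
Only frequencies up to $\Lambda$ occur. So the mean square of its $\|\cdot\|_\kappa$ norm is $O(\kappa^{-1}\log\kappa)$.

By Lemma \ref{lem.conv}(b), $\E\|\Xi_J\|_\kappa^2\lesssim1$, and under the assumption on $\theta_n$ we have $\Xi_n\Rightarrow\Xi/6$. For any $h$ independent of $\chi$, \eqref{ebeta} gives $\E|\la\chi,h\ra|^2\lesssim\E\|h\|_\kappa^2$. Both claims now follow from Corollary \ref{cor.prod}, Lemma \ref{lem.neg} and H\"older's inequality.
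\end{proof}

\section{Refactorization and the B\"acklund Transformations}

In this section we prove Theorem \ref{thm.B}. We begin with one variable. The operator $(v-\partial_x)(V-\partial_x)$ is conjugate to $\partial_x^2-r'-r^2$ with $r=(V-v)/2$. The next lemma passes from $r$ to the other periodic Miura preimage of $r'+r^2$. These two preimages are the endpoints of the fibre described in \cite{KPST}.

\begin{lemma}\label{lem.swap}
Let $V$ and $v$ be rows of means $K>\kappa$. Put $q=h_v/R_Vh_v$, $\tilde V=v+q$ and $\tilde v=V-q$. Then $\tilde V$ and $\tilde v$ are rows of means $K$ and $\kappa$, and
\begin{equation}\label{swap}
R_VR_v=R_{\tilde v}R_{\tilde V}\quad\text{on }\mathcal F_\lambda,\ \lambda<K .
\end{equation}
If $V$ and $v$ are independent and white, then so are $\tilde V$ and $\tilde v$.
\end{lemma}

\begin{proof}
The function $q$ is positive, continuous and periodic, and $\tilde v=(\log R_Vh_v)'$. Thus $\tilde v$ has mean $\kappa$, and
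\[
V-v=q-(\log q)',\qquad \tilde V-\tilde v=q+(\log q)',\qquad \tilde V+\tilde v=V+v .
\]
For smooth rows these identities give $(v-\partial_x)(V-\partial_x)=(\tilde V-\partial_x)(\tilde v-\partial_x)$. This is \eqref{swap} for $\lambda\ne\kappa$. The case $\lambda=\kappa$ follows on multiplying by $\kappa-\lambda$ and letting $\lambda\to\kappa$. General rows follow by continuity.

For independent white rows, $V+v$ and $V-v$ are independent. So it suffices to show that $\tilde V-\tilde v$ has the law of $V-v$. The function $\vartheta(x)=\log q(-x)$ is a periodic solution of
\begin{equation}\label{ode}
\vartheta'+e^\vartheta=W'.
\end{equation}
Here $W'(x)=(V-v)(-x)$, so $W$ is a Brownian motion of variance $2\sigma^2$ on $[0,1]$, conditioned on $W(1)=K-\kappa$. We shall show that the law of $\vartheta$ is invariant under reflection. Then $\log q$ has the law of $\vartheta$, and hence $\tilde V-\tilde v$ has the law of $W'$, as required.

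Remove the conditioning, and solve \eqref{ode} with $\vartheta(0)=c$:
\[
e^{-\vartheta(x)}=e^{-W(x)}\Big(e^{-c}+\int_0^xe^W\Big).
\]
Put $\Delta=\vartheta(1)-\vartheta(0)$ and $L=\int_0^1e^\vartheta=W(1)-\Delta$. For fixed $W$, the map $c\mapsto\Delta$ is a diffeomorphism onto $(-\infty,W(1))$, with $|d\Delta/dc|=1-e^{-L}$.

Give $(W,\Delta)$ the measure $\mathbb P(dW)\,d\Delta$ on $\{\Delta<W(1)\}$. By this change of variables and Girsanov's theorem, the induced measure of $\vartheta$ has density
\[
(1-e^{-L})\exp\Big(\frac L2-\frac{e^{\vartheta(1)}-e^{\vartheta(0)}}{2\sigma^2}-\frac1{4\sigma^2}\int_0^1e^{2\vartheta}\Big)
\]
with respect to Wiener measure with Lebesgue starting point.

Disintegrate both measures in $\Delta$. Tested against bounded continuous functionals with bounded support, the disintegrations are continuous in $\Delta$, so they agree at $\Delta=0$. There the density and the Brownian loop measure are both invariant under reflection, and so is $L=W(1)$. This proves the claim for almost every positive value of $W(1)$, and for every such value by continuity.
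\end{proof}

\begin{proposition}\label{prop.inter}
Fix $\kappa\in\R$. Let $v=v_\kappa$ and $\tilde u=D_\kappa u$.\newline
(i) $\tilde u$ has law $\mu$. For each $y$, the restriction of $\tilde u$ below $y$ is independent of $v(y)$.\newline
(ii) Let $\tilde U$ be the propagator of $\tilde u$. For all $s<y$ and $\lambda\in\R$, almost surely,
\[
U(y,s)R_{v(s)}=R_{v(y)}\tilde U(y,s)\quad\text{on }\mathcal F_\lambda .
\]
\end{proposition}

\begin{proof}
We use Section \ref{sec.rows} with a large parameter $K$, to which $a$ and $b$ now refer. Let $V_n$ be the rows of mean $K$ in the standard coupling with $u$, and put $v^0=v(0)$. Apply Lemma \ref{lem.swap} to $(V_n,T_av^{n-1})$ for $n=1,2,\dots$, and call the result $(\tilde V_n,v^n)$.

By induction and (H3), $\tilde V_1,\dots,\tilde V_n,v^n$ are independent white rows. By \eqref{AR} and \eqref{swap},
\begin{equation}\label{discinter}
A_{V_n}\cdots A_{V_1}R_{v^0}=R_{v^n}A_{\tilde V_n}\cdots A_{\tilde V_1},\qquad
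\tilde V_n-V_n=T_av^{n-1}-v^n .
\end{equation}

On $\mathcal F_\kappa$, the first identity gives $h_{v^n}\propto A_{V_n}\cdots A_{V_1}h_{v^0}$. Let $K\to\infty$ and $nb\to y$. By Corollary \ref{cor.prod}, the bridge of $v^n$ converges in measure to that of $v(y)$. Its law is fixed. So it converges in mean square, and in probability in $C(\T)$.

Let $\varphi$ be a test function supported in $y>0$, and put $\varphi_n=\varphi(\cdot,nb)$. By the second identity in \eqref{discinter}, the noises \eqref{noise} of $\tilde V$ and $V$ differ by
\[
\sqrt{2b}\sum_n\la v^n,T_{-a}\varphi_{n+1}-\varphi_n\ra=2b\sum_n\la v^n,\partial_x\varphi_n\ra+O(K^{-1})\to2\la v,\varphi_x\ra
\]
in $L^2(\mu)$. Hence the noise of $\tilde V$ converges to $\tilde u$ on $y>0$. So $\tilde u$ is white noise there, and its restriction to $(0,y)$ is independent of $v(y)$. The starting height $0$ was arbitrary, and (i) follows.

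For deterministic $f\in\mathcal F_\lambda$, Corollary \ref{cor.prod} identifies the limiting joint law of the noise of $\tilde V$ and of $A_{\tilde V_n}\cdots A_{\tilde V_1}f$. By Lemma \ref{lem.soft}(b), the latter converges in probability to $\tilde U(y,0)f$. Now pass to the limit in \eqref{discinter} for a countable dense set of $f$. This proves (ii) for $s=0$, and hence for every $s$.
\end{proof}

\begin{corollary}\label{cor.darboux}
Let tildes refer to $D_\kappa u$. For each $y$, almost surely,
\[
\psi_\lambda\propto R_{v_\kappa}\tilde\psi_\lambda\quad(\lambda\ne\kappa),\qquad
\tilde\chi_\lambda\propto R_{v_\kappa}^t\chi_\lambda\quad(\lambda\ne\kappa),\qquad
\tilde\chi_\kappa\propto1/\psi_\kappa .
\]
\end{corollary}

\begin{proof}
Each right-hand side has constant sign. By Proposition \ref{prop.inter}(ii) or its transpose, it is carried to a multiple of itself by the appropriate propagator, along $y+\Z$. Apply (H2).
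\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.B}]
By Proposition \ref{prop.inter}, $D_\kappa$ preserves $\mu$. It commutes with translations by the uniqueness in (H2). By Corollary \ref{cor.darboux}, $u=\tilde u-2\partial_x^2\log\tilde\chi_\kappa$, so $D_\kappa$ is invertible.

For $\lambda\ne\kappa$, the same corollary shows that $\psi_\lambda/\psi_\kappa$ is $C^1$ in $x$, and that
\[
\psi_\kappa\tilde\psi_\lambda\propto\psi_\kappa\psi_\lambda\,|\partial_x\log(\psi_\lambda/\psi_\kappa)| .
\]
The right-hand side is symmetric in $\kappa$ and $\lambda$. Hence so is $D_\lambda D_\kappa u=u-2\partial_x^2\log(\psi_\kappa\tilde\psi_\lambda)$.
\end{proof}

\section{B\"acklund Transformations with Large Parameter}

In this section we identify the generator of the iteration of $E_\kappa$. Let $\mathcal G$ be the abelian group generated by the translations and the maps $D_\kappa$, and put
\[
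\mathfrak F=\{F_\varphi\circ g:\varphi\in\mathcal T,\ g\in\mathcal G\}.
\]

\begin{lemma}\label{lem.gen}
The family $\mathfrak F$ generates the Borel $\sigma$-algebra modulo null sets.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the completed $\sigma$-algebra generated by $\mathfrak F$. For $\kappa>0$, both $\rho$ and $\tilde\rho=\rho[D_\kappa u]$ are $\Sigma$-measurable. At a fixed $y$, normalize so that $\psi=R_{v_\kappa}\tilde\psi$, $\tilde\chi=R_{v_\kappa}^t\chi$ and $Z=1$. Put $\eta=\psi\tilde\chi$. Since $(\psi/\psi_\kappa)'=-\tilde\psi/\psi_\kappa$ and $(\psi_\kappa\tilde\chi)'=\psi_\kappa\chi$, we have
\[
\eta'=\rho-\tilde\rho,\qquad \tilde\rho/\eta=v_\kappa-v_0 .
\]
Thus $\eta$ is the unique positive primitive of $\rho-\tilde\rho$ with $\int_\T\tilde\rho/\eta=\kappa$. So $v_\kappa-v_0$ is $\Sigma$-measurable.

Let $p\ne0$. The stationary process $y\mapsto\la v_0(y),e_p\ra$ has a finite spectral measure. By \eqref{shear}, $\E|\la v_\kappa,\theta e_p\ra|^2$ is the integral against this measure of a translate of $|\widehat\theta|^2$ by $\pm2\kappa p$. It tends to zero as $\kappa\to\infty$. Hence $v_0$ is $\Sigma$-measurable.

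Finally, let $j_\varepsilon$ be a nonnegative even mollifier and put $\psi^\varepsilon=j_\varepsilon*\psi$. It\^o's formula gives
\[
\partial_y\log\psi^\varepsilon=\frac{\psi^\varepsilon_{xx}}{\psi^\varepsilon}
-\sigma^2\Big(\frac{j_\varepsilon^2*\psi^2}{(\psi^\varepsilon)^2}-1\Big)-\frac{j_\varepsilon*(u\psi)}{\psi^\varepsilon}.
\]
Test this with $\varphi=\theta e_p$, $p\ne0$. All terms but the last are unchanged when $\psi$ is multiplied by a function of $y$, so they are determined by $v_0$. The last term is the It\^o integral of $-\psi\,j_\varepsilon*(\varphi/\psi^\varepsilon)$. It tends to $-\la u,\varphi\ra$ in probability, because $\psi$ is continuous and positive. Hence $u$ is $\Sigma$-measurable.
\end{proof}

Put $G=T_{-a}D_\kappa$, so that $(E_\kappa^ju)(x,y)=(G^ju)(x,y+jb)$. A superscript $(j)$ refers to $G^ju$, and $v^{(j)}=v_\kappa[G^ju]$.

Fix $y$. The restriction of $G^ju$ below $y$ determines both $v^{(j)}(y)$ and the restriction of $G^{j+1}u$ below $y$. By Proposition \ref{prop.inter}(i), these two are independent. Consequently
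\begin{equation}\label{indep}
\chi(y),\quad v^{(0)}(y),\ \dots,\ v^{(J-1)}(y),\quad \psi^{(J)}(y)
\end{equation}
are independent, provided that the first and last are normalized to be exponentials of bridges. By Corollary \ref{cor.darboux} and \eqref{AR}, we can normalize the remaining functions at height $y$ so that
\begin{equation}\label{chain}
\psi^{(j)}=A_{v^{(j)}}\psi^{(j+1)},\qquad \chi^{(j+1)}=A_{v^{(j)}}^t\chi^{(j)}.
\end{equation}
Then $\la\chi^{(j)},\psi^{(j)}\ra$ does not depend on $j$.

With $n=J-j$, $V_n=v^{(j)}(y)$ and $f_n=\psi^{(j)}(y)$, these variables have the joint law considered in Proposition \ref{prop.source}.

\begin{lemma}\label{lem.rep}
Let $\varphi=\theta e_p$ and $0\le i\le J$. Let $X_\kappa(y)$ be the variable of Proposition \ref{prop.source} formed from \eqref{indep}, with $\theta_{J-j}=\theta(y-(j+1)b)$ for $j<i$ and $\theta_{J-j}=0$ otherwise. Then
\[
F_\varphi\circ E_\kappa^i-F_\varphi=\kappa^{-1}\int X_\kappa(y)\,dy+O(\kappa^{-2})\quad\text{in }L^1(\mu).
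\]
\end{lemma}

\begin{proof}
Put $\varrho_j(y)=\la\rho^{(j)}(y),e_p\ra$. Then $|\varrho_j|\le1$ and $F_\varphi\circ E_\kappa^j=\int\theta(y-jb)\varrho_j\,dy$. Taylor's formula for $\theta$ and an integration by parts give
\[
F_\varphi\circ E_\kappa^{j+1}-F_\varphi\circ E_\kappa^j
=\int\theta(y-(j+1)b)\big(\varrho_{j+1}-\varrho_j+b\varrho_j'\big)\,dy+O(b^2).
\]
By \eqref{chain},
\[
\varrho_{j+1}-\varrho_j=\frac{\la\chi^{(j)},A_{v^{(j)}}(e_p\psi^{(j+1)})-e_p\psi^{(j)}\ra}{\la\chi^{(j)},\psi^{(j)}\ra}.
\]
The second entry of the pairing in the numerator is at most $2\psi^{(j)}$ in modulus. By \eqref{ebeta}, replacing $\chi^{(j)}$ there by $\Pi_\Lambda\chi^{(j)}$ changes the quotient by $O(\Lambda^{-1/2})=O(\kappa^{-4})$ in $L^1(\mu)$. Lemma \ref{lem.current} gives the same bound for truncating $\varrho_j'$.

After these truncations, the integrand is $\kappa^{-1}Z_\kappa^{-1}\la\chi^{(j)},S_{J-j}\ra$, with $S_n$ as in \eqref{rec}. By \eqref{chain}, $\sum_j\la\chi^{(j)},S_{J-j}\ra=\la\chi,\Xi_J\ra$. There are $O(\kappa^2)$ errors, each of size $O(\kappa^{-4})$.
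\end{proof}

\begin{corollary}\label{cor.id}
For $F\in\mathfrak F$ and $|i|\le J$, we have $\|F\circ E_\kappa^i-F\|_{L^1}\lesssim\kappa^{-1}$. In particular, $E_\kappa^i$ tends to the identity in probability, uniformly in $|i|\le J$.
\end{corollary}

\begin{proof}
The variable $X_\kappa(y)$ vanishes for $y$ outside a fixed interval, and it is bounded in $L^1$ by Proposition \ref{prop.source}. This gives the estimate for $F_\varphi$ and $i\ge0$. The general estimate follows because $\mathcal G$ is abelian and preserves $\mu$. Now use Lemmas \ref{lem.gen} and \ref{lem.soft}(a).
\end{proof}

The next lemma says that the rows on a single horizontal line reproduce the noise in the strip below it.

\begin{lemma}\label{lem.noise}
Let $\varphi=\theta e_p$ with $p\ne0$. Let $\mathcal I$ be an open interval such that $\operatorname{supp}\theta\subset(y-1,y)$ for all $y\in\mathcal I$. Put
\[
w_\kappa(y)=\sqrt{2b}\sum_{j=0}^{J-1}\theta(y-jb)\la v^{(j)}(y),e_p\ra .
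\]
Then $\E|w_\kappa(y)-\la u,\varphi\ra|^2\to0$ in $L^1_{\rm loc}(\mathcal I)$.
\end{lemma}

\begin{proof}
Take $0\le\zeta\in C_0^\infty(\mathcal I)$ with $\int\zeta=1$, and put $\zeta_j(y)=\zeta(y)\theta(y-jb)$. For large $\kappa$, this vanishes when $j\le0$ or $j\ge J$. By the definition of $G$,
\[
2\partial_xv^{(j)}=G^ju-T_aG^{j+1}u .
\]
Pair this with $\zeta_je_p$ and sum by parts in $j$:
\[
-2ip\sum_j\la v^{(j)},\zeta_je_p\ra=\sum_j\la G^ju,(\zeta_j-e^{ipa}\zeta_{j-1})e_p\ra .
\]
Now $\zeta_j-e^{ipa}\zeta_{j-1}=-ipa\zeta_j+O(\kappa^{-2})$, and each $G^ju$ has law $\mu$. Hence, in $L^2(\mu)$,
\[
\int\zeta w_\kappa\,dy=b\sum_{j=0}^{J-1}\la E_\kappa^ju,\zeta(\cdot+jb)\varphi\ra+O(\kappa^{-1}).
\]
By Corollary \ref{cor.id} and the Gaussian moment bounds, we may replace $E_\kappa^ju$ by $u$, with an error $o(1)$ in $L^2(\mu)$. Since $\int_0^1\zeta(\cdot+s)\,ds=1$ on $\operatorname{supp}\theta$, we obtain $\int\zeta w_\kappa\,dy\to\la u,\varphi\ra$.

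On the other hand, the rows are independent, so $\E|w_\kappa(y)|^2\to\E|\la u,\varphi\ra|^2$ uniformly on $\operatorname{supp}\zeta$. Expanding the square gives $\int\zeta\,\E|w_\kappa-\la u,\varphi\ra|^2\,dy\to0$.
\end{proof}

\begin{proposition}\label{prop.gen}
Let $\delta_\kappa=J/(12\kappa^3)$. For every $\varphi\in\mathcal T$,
\[
\delta_\kappa^{-1}\big(F_\varphi\circ E_\kappa^J-F_\varphi\big)\to\mathcal A_\varphi\quad\text{in }L^1(\mu).
\]
\end{proposition}

\begin{proof}
We may take $\varphi=\theta e_p$. It suffices to prove convergence along a subsequence of any given sequence of parameters. By Lemma \ref{lem.noise} and a diagonal argument, choose the subsequence so that, for almost every $y$, the noise \eqref{noise} of the rows $V_n=v^{(J-n)}(y)$ converges in probability to $u(\cdot,y-1+\cdot)$ on a countable dense set of test functions supported in $\T\times(0,1)$.

Fix such a $y$. The function $\chi(y)$ does not depend on $\kappa$. By Corollary \ref{cor.id}, Lemma \ref{lem.soft}(a) and continuity in $y$,
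\[
\psi^{(J)}(y)=\psi[E_\kappa^Ju](y-Jb)\to\psi(y-1)
\]
in probability, both sides being normalized as exponentials of bridges. Proposition \ref{prop.source} gives the limiting joint law of these data and of $X_\kappa(y)$, taken with $i=J$. By Lemma \ref{lem.soft}(b),
\[
X_\kappa(y)\to\tfrac16[S_\varphi]_{y-1}^y
\]
in probability. The uniform bound in $L^{3/2}$ gives convergence in $L^1(\mu)$, and it allows us to integrate in $y$.

By additivity, $[S_\varphi]_{y-1}^y=P(y)-P(y-1)$, where $P$ is bounded in $L^1(\mu)$, vanishes for large negative $y$, and equals $\mathcal A_\varphi$ for large positive $y$. So its integral over $y$ is $\mathcal A_\varphi$. Since $\kappa\delta_\kappa\to1/6$, Lemma \ref{lem.rep} completes the proof.
\end{proof}

\section{Application to KP-II}

We now prove the remaining theorems. Let $\mathcal U_\kappa H=H\circ E_\kappa^J$ and $B_\kappa=(\mathcal U_\kappa-1)/\delta_\kappa$, acting on $L^1(\mu)$. These operators commute, and each $e^{tB_\kappa}$, $t\ge0$, is a contraction. For $F=F_\varphi\circ g\in\mathfrak F$, Proposition \ref{prop.gen} gives $B_\kappa F\to\mathcal A_\varphi\circ g$.

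\begin{proof}[Proof of Theorem \ref{thm.flow}]
Let $t\ge0$ and $F\in\mathfrak F$. By commutativity and Duhamel's formula,
\begin{equation}\label{duh}
\|e^{tB_\kappa}F-e^{tB_{\kappa'}}F\|_{L^1}\le t\,\|B_\kappa F-B_{\kappa'}F\|_{L^1}\to0
\end{equation}
as $\kappa,\kappa'\to\infty$. The operator $e^{tB_\kappa}$ is the average of $\mathcal U_\kappa^n$ over a Poisson variable $n$ of mean $t/\delta_\kappa$. Therefore
\[
\|e^{tB_\kappa}F-\mathcal U_\kappa^{\lfloor t/\delta_\kappa\rfloor}F\|_{L^1}
\le\big(1+\sqrt{t/\delta_\kappa}\,\big)\,\delta_\kappa\|B_\kappa F\|_{L^1}\to0 .
\]
The exponents $J\lfloor t/\delta_\kappa\rfloor$ and $\lfloor12\kappa^3t\rfloor$ differ by at most $J$. By Corollary \ref{cor.id}, $F\circ E_\kappa^{\lfloor12\kappa^3t\rfloor}$ is therefore Cauchy in $L^1(\mu)$.

The same argument applies to $t<0$. Indeed, $(\mathcal U_\kappa^{-1}-1)F/\delta_\kappa=-\mathcal U_\kappa^{-1}B_\kappa F$ converges, since $\mathcal U_\kappa^{-1}\to1$ strongly.

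Lemmas \ref{lem.gen} and \ref{lem.soft}(a) now give $\Phi_t$ and property (i). They also show that the composition operators converge strongly on $L^1(\mu)$. This yields the group law and (iii). Finally, $\|F\circ\Phi_t-F\|_{L^1}\le|t|\lim\|B_\kappa F\|_{L^1}$, so continuity in $t$ follows from Lemma \ref{lem.soft}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.eq}]
By Proposition \ref{prop.gen}, $\mathcal A_\varphi\in L^1(\mu)$. For $t\ge0$ and $n=\lfloor t/\delta_\kappa\rfloor$,
\[
\mathcal U_\kappa^nF_\varphi-F_\varphi=\int_0^{n\delta_\kappa}\mathcal U_\kappa^{\lfloor s/\delta_\kappa\rfloor}B_\kappa F_\varphi\,ds .
\]
Dominated convergence gives \eqref{integral}. Negative times follow from the group law.

Let $\Psi_t$ be another family with the stated properties. It induces a strongly continuous group of isometries of $L^1(\mu)$ which commutes with $\mathcal G$. By \eqref{integral}, its generator $B$ satisfies $B(F_\varphi\circ g)=\mathcal A_\varphi\circ g$. So \eqref{duh} holds with $B$ in place of $B_{\kappa'}$, and $F\circ\Psi_t=F\circ\Phi_t$ for all $F\in\mathfrak F$ and $t\ge0$. By Lemma \ref{lem.gen} and the group law, $\Psi_t=\Phi_t$ for all $t$.
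\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.KP}]
For $p=0$ all terms vanish, so let $p\ne0$. Put $\tau=1/(12\kappa^3)$ and $v=v_\kappa[u^\kappa(t)]$. Let $\mathcal S=\exp(-a\partial_x-b\partial_y+\tau\partial_t)$, a translation in space and time. By construction $D_\kappa u^\kappa=\mathcal Su^\kappa$, so
\[
2\partial_xv=(1-\mathcal S)u^\kappa,\qquad q^\kappa=a^{-1}\partial_x^{-1}(1-\mathcal S)u^\kappa .
\]
Put $P=\partial_y-\partial_x^2$. Since $q^\kappa+C_\kappa=2a^{-1}(v-a^{-1})$, (H4) gives
\[
3\partial_x(q^\kappa+C_\kappa)^2=\frac{12}{a^2}\Big(\tfrac12\big(P-2a^{-1}\partial_x\big)\partial_x^{-1}(1-\mathcal S)+\partial_x\Big)u^\kappa .
\]
Move these operators onto the test function. By \eqref{ab} and Taylor's formula,
\[
1-\mathcal S=a\partial_x+\tfrac12a^2P-a^3\big(\tfrac1{12}\partial_t+\tfrac12\partial_x\partial_y-\tfrac16\partial_x^3\big)+O(a^4).
\]
The operator giving $q^\kappa$ is thus $1+O(a)$. The operator in the second formula is
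\[
\partial_t+6\partial_x\partial_y-2\partial_x^3+3\partial_x^{-1}P^2+O(a)=\partial_t+\partial_x^3+3\partial_x^{-1}\partial_y^2+O(a).
\]
The errors vanish in $L^2(\mu)$ because each $u^\kappa(t)$ has law $\mu$. The main terms converge by Theorem \ref{thm.flow} and dominated convergence.
\end{proof}

\appendix

\section{Smooth Solutions}\label{app.smooth}

Here we check that \eqref{Lax} is a form of the KP-II equation. Let $u,\psi,\chi$ be smooth functions of $(x,y,t)$, periodic in $x$, with $\psi,\chi>0$ and $\int_\T u\,dx=0$. Put
\[
L=\partial_y-\partial_x^2+u,\qquad \mathcal P=-4\partial_x^3+6u\partial_x+3u_x+3\partial_x^{-1}u_y,
\]
where the last two terms act by multiplication. Assume that $L\psi=0$ and $L^t\chi=0$, and let $\rho=\psi\chi$.

\begin{proposition}
The Lax equations $\psi_t=\mathcal P\psi$, $\chi_t=-\mathcal P^t\chi$ imply \eqref{Lax}, and \eqref{Lax} implies \eqref{KP}.
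\end{proposition}

\begin{proof}
Put $f=(\psi_t-\mathcal P\psi)/\psi$ and $g=(\chi_t+\mathcal P^t\chi)/\chi$. A direct computation shows that $\rho(f+g)$ is the difference of the two sides of \eqref{Lax}. This gives the first claim.

Let $e$ be the left-hand side of \eqref{KP}, so that $L_t-[\mathcal P,L]=e$. Differentiating $L\psi=0$ and $L^t\chi=0$ in $t$ gives
\[
f_y-f_{xx}-2\frac{\psi_x}\psi f_x=-e=-g_y-g_{xx}-2\frac{\chi_x}\chi g_x .
\]
If \eqref{Lax} holds, then $g=-f$, and hence $(\rho f_x)_x=0$. Periodicity forces $f_x=0$. So $e=-f_y$ is independent of $x$. Since $e$ has mean zero in $x$, it vanishes.
\end{proof}

\section{Related Work}\label{app.work}

\noindent\textit{Initial value problem for KP-II:} Bourgain \cite{Bo} proved global well-posedness in $L^2$ on the torus and the plane. Rougher data were treated by Gr\"unrock, Panthee and Silva \cite{GPS} on cylinders, by Hadac, Herr and Koch \cite{HHK} in the critical space on the plane, and by Herr, Schippa and Tzvetkov \cite{HST} on the torus. For recent work on scattering, see Chen \cite{Ch}. None of these results applies to white noise.

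\smallskip\noindent\textit{Miura and B\"acklund maps:} Kenig and Martel \cite{KM} used the Miura map of KP-II to solve the modified equation. Pompili \cite{Po} studied the B\"acklund transformation near the line soliton through the forced Burgers equation. The formal principle that such a transformation shifts all the times of the KP hierarchy goes back to Miwa \cite{Mi}. It suggests the definition of $E_\kappa$.

\smallskip\noindent\textit{White noise for KdV:} Quastel and Valk\'o \cite{QV} proved invariance on the circle using the Miura map, and Oh \cite{Oh} gave another proof. The closest precedent for our theorems is the work of Killip, Murphy and Vi\c san \cite{KMV} on the line. They construct the flow as a limit of commuting flows, following \cite{KV}, and express the equation through the diagonal Green's function. We borrow both ideas, with $\rho$ in the role of the Green's function. Our approximations are discrete, and the averaging over B\"acklund iterates on a fixed line is, as far as we know, new.

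\smallskip\noindent\textit{Directed polymers:} Several of our tools are versions of known results.
\newline$\bullet$ The products in Section \ref{sec.rows} are partition functions of a periodic form of the O'Connell--Yor polymer \cite{OY}. Corollary \ref{cor.prod} is an intermediate disorder limit in the sense of \cite{AKQ}; for this model on the line, see \cite{Ni}.
\newline$\bullet$ Lemma \ref{lem.swap} is a periodic Burke property. Compare \cite{OY} and Corwin, Gu and Sorensen \cite{CGS}. Its proof follows the change of variables of Cambronero and McKean \cite{CM}. Croydon and Sasada \cite{CS} use such properties to find invariant measures for discrete integrable systems.
\newline$\bullet$ That $D_\kappa$ preserves $\mu$ is the known time reversal symmetry of the stationary Burgers equation; see \cite{GP}. Intertwinings related to Proposition \ref{prop.inter} describe its jointly invariant measures \cite{GRSS,CGS}.
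\newline$\bullet$ Convexity was used to bound lower tails, as in Lemma \ref{lem.neg}, in \cite{MF,PV}.

\smallskip\noindent\textit{Other probabilistic aspects of KP:} Quastel and Remenik \cite{QR} showed that distribution functions of the KPZ fixed point give solutions of KP-II. Quastel and Rodriguez \cite{QRo} give a path integral representation of solutions. In those works the solution of KP-II is deterministic.

\begin{thebibliography}{99}
\bibitem{AKQ} T. Alberts, K. Khanin, J. Quastel, The intermediate disorder regime for directed polymers in dimension $1+1$, \emph{Ann. Probab.} 42 (2014).
\bibitem{BG} L. Bertini, G. Giacomin, Stochastic Burgers and KPZ equations from particle systems, \emph{Comm. Math. Phys.} 183 (1997).
\bibitem{Bo} J. Bourgain, On the Cauchy problem for the Kadomtsev--Petviashvili equation, \emph{Geom. Funct. Anal.} 3 (1993).
\bibitem{CM} S. Cambronero, H. P. McKean, The ground state eigenvalue of Hill's equation with white noise potential, \emph{Comm. Pure Appl. Math.} 52 (1999).
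\bibitem{Ch} X. Chen, Scattering for the KP-II equation, arXiv:2610.13753.
\bibitem{CGS} I. Corwin, Y. Gu, E. Sorensen, Periodic Pitman transforms and jointly invariant measures, preprint (2024).
\bibitem{CS} D. Croydon, M. Sasada, Detailed balance and invariant measures for discrete KdV- and Toda-type systems, preprint (2020).
\bibitem{Eh} A. Ehrhard, Sym\'etrisation dans l'espace de Gauss, \emph{Math. Scand.} 53 (1983).
\bibitem{FQ} T. Funaki, J. Quastel, KPZ equation, its renormalization and invariant measures, \emph{Stoch. PDE Anal. Comput.} 3 (2015).
\bibitem{GJ} P. Gon\c calves, M. Jara, Nonlinear fluctuations of weakly asymmetric interacting particle systems, \emph{Arch. Ration. Mech. Anal.} 212 (2014).
\bibitem{GRSS} S. Groathouse, F. Rassoul-Agha, T. Sepp\"al\"ainen, E. Sorensen, Jointly invariant measures for the Kardar--Parisi--Zhang equation, \emph{Ann. Probab.} 53 (2025).
\bibitem{GPS} A. Gr\"unrock, M. Panthee, J. D. Silva, On KP-II type equations on cylinders, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009).
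\bibitem{GK} Y. Gu, T. Komorowski, KPZ on torus: Gaussian fluctuations, \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 60 (2024).
\bibitem{GP} M. Gubinelli, N. Perkowski, Energy solutions of KPZ are unique, \emph{J. Amer. Math. Soc.} 31 (2018).
\bibitem{HHK} M. Hadac, S. Herr, H. Koch, Well-posedness and scattering for the KP-II equation in a critical space, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009); erratum, 27 (2010).
\bibitem{HST} S. Herr, R. Schippa, N. Tzvetkov, The Cauchy problem for the periodic Kadomtsev--Petviashvili II equation below $L^2$, preprint (2024).
\bibitem{KPST} T. Kappeler, P. Perry, M. Shubin, P. Topalov, The Miura map on the line, \emph{Int. Math. Res. Not.} (2005); arXiv:math/0506411.
\bibitem{KM} C. Kenig, Y. Martel, Global well-posedness in the energy space for a modified KP II equation via the Miura transform, \emph{Trans. Amer. Math. Soc.} 358 (2006).
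\bibitem{KMV} R. Killip, J. Murphy, M. Vi\c san, Invariance of white noise for KdV on the line, \emph{Invent. Math.} 222 (2020).
\bibitem{KV} R. Killip, M. Vi\c san, KdV is well-posed in $H^{-1}$, \emph{Ann. of Math.} 190 (2019).
\bibitem{Mi} T. Miwa, On Hirota's difference equations, \emph{Proc. Japan Acad. Ser. A} 58 (1982).
\bibitem{MF} G. Moreno Flores, On the (strict) positivity of solutions of the stochastic heat equation, \emph{Ann. Probab.} 42 (2014).
\bibitem{Mu} C. Mueller, On the support of solutions to the heat equation with noise, \emph{Stochastics Stochastics Rep.} 37 (1991).
\bibitem{Ni} M. Nica, Intermediate disorder limits for multi-layer semi-discrete directed polymers, \emph{Electron. J. Probab.} 26 (2021).
\bibitem{OY} N. O'Connell, M. Yor, Brownian analogues of Burke's theorem, \emph{Stochastic Process. Appl.} 96 (2001).
\bibitem{Oh} T. Oh, Invariance of the white noise for KdV, \emph{Comm. Math. Phys.} 292 (2009).
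\bibitem{PV} G. Paouris, P. Valettas, A Gaussian small deviation inequality for convex functions, \emph{Ann. Probab.} 46 (2018).
\bibitem{Po} L. Pompili, On the B\"acklund transform and the stability of the line soliton of the KP-II equation on $\R^2$, arXiv:2412.12530.
\bibitem{QR} J. Quastel, D. Remenik, KP governs random growth off a one dimensional substrate, arXiv:1908.10353.
\bibitem{QRo} J. Quastel, C. A. Rodriguez, Airy path integral representation for the Kadomtsev--Petviashvili equation, arXiv:2611.31500.
\bibitem{QV} J. Quastel, B. Valk\'o, KdV preserves white noise, \emph{Comm. Math. Phys.} 277 (2008).
\bibitem{Ro} T. Rosati, Synchronization for KPZ, \emph{Stoch. Dyn.} 22 (2022).
\bibitem{Si} Ya. G. Sinai, Two results concerning asymptotic behavior of solutions of the Burgers equation with force, \emph{J. Stat. Phys.} 64 (1991).
\end{thebibliography}

\end{document}
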